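\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,esint}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\Car}{\mathcal C}
\newcommand{\M}{\mathcal M}
\newcommand{\bb}{\mathbf b}
\newcommand{\Dh}{D_t^{1/2}}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\LD}{LD}

\begin{document}

\title[Transversally independent operators and regular graphs]{Parabolic uniform rectifiability of a graph is characterized by any transversally independent operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

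\begin{abstract}
Let $\Omega$ be the region above the graph $x_0=\psi(x,t)$ of a Lip(1,1/2) function, and let $H=\partial_t-\dv A\nabla$, where $A$ is real, bounded, elliptic and independent of $x_0$. We assume neither symmetry of $A$ nor any regularity in $(x,t)$. We prove the equivalence of three conditions:
\begin{itemize}
\item[(i)] $\Dh\psi$ lies in parabolic BMO, that is, $\partial\Omega$ is parabolic uniformly rectifiable.
\item[(ii)] Bounded solutions of $Hu=0$ satisfy Carleson measure estimates.
\item[(iii)] The parabolic measure of $H$ is an $A_\infty$ weight.
\end{itemize}
For the heat operator, the equivalence of (i) and (iii) is due to Lewis and Murray, and to Bortz, Hofmann, Martell and Nystr\"om. For a boundary that does not move, (iii) is due to Auscher, Egert and Nystr\"om. Our main result is the free boundary implication from (iii) to (i), which holds with merely measurable coefficients and with no hypothesis on the adjoint operator.
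\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For an elliptic equation above a Lipschitz graph, the Dirichlet problem is solvable in some $L^p$ as soon as the coefficients are real and independent of the direction transversal to the graph \cite{JK,KKoPT,HKMP}. No smoothness is required. The shape of the graph plays no role, because flattening it produces another operator of the same kind.

For parabolic equations this reduction is unavailable. Flattening a moving boundary $x_0=\psi(x,t)$ creates the drift $\partial_t\psi\,\partial_{x_0}$, and $\partial_t\psi$ is only a distribution. The difficulty is real: caloric measure can be singular on a Lip(1,1/2) graph \cite{KW}. For the heat equation, $L^p$ solvability holds exactly when $\psi$ has half a time derivative in BMO \cite{LM,BHMNa}. For transversally independent coefficients that are measurable in space and time, solvability is known when the boundary is flat, and hence when it does not move \cite{AEN18}.

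This leaves the question of which moving boundaries are admissible for such an operator. One might expect the answer to depend on the coefficients, since they can oscillate at all the scales at which the boundary does. We show that it does not.

\subsection{Main result}
Let $n\ge2$, and write the points of space-time as $(x_0,z)$, with $z=(x,t)\in\R^{n-1}\times\R=\R^n$. Throughout, $A=A(z)$ is a real measurable $n\times n$ matrix, independent of $x_0$, with
\begin{equation}\label{eq:ell}
A\xi\cdot\xi\ge\Lambda^{-1}|\xi|^2,\qquad |A\xi|\le\Lambda|\xi|.
\end{equation}
We set
\[
H=\partial_t-\dv A\nabla,\qquad H^*=-\partial_t-\dv A^T\nabla,\qquad \Omega_\psi=\{x_0>\psi(z)\}.
\]
The remaining terminology is fixed in Section~\ref{sec:prelim}.

\begin{definition}[Carleson measure estimates, CME]
We say that \emph{CME holds for $H$ in $\Omega_\psi$} if, for all bounded weak solutions of $Hu=0$ in $\Omega_\psi$ and all parabolic cubes $Q\subset\R^n$,
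\[
\int_Q\int_0^{\ell(Q)}|\nabla u(\psi(z)+s,z)|^2\,s\,ds\,dz\le C\|u\|_\infty^2|Q|.
\]
\end{definition}

\begin{theorem}[Regular $\iff$ CME $\iff$ $A_\infty$]\label{th:all}
Let $\psi$ be Lip(1,1/2), and let $A=A(z)$ satisfy \eqref{eq:ell}. The following are equivalent.
\begin{enumerate}
\item $\psi$ is regular, that is, $\Dh\psi\in\mathrm{BMO}_{\rm par}(\R^n)$.
\item CME holds for $H$ in $\Omega_\psi$.
\item The parabolic measure of $H$ in $\Omega_\psi$ is in $A_\infty$.
\end{enumerate}
The constants in each condition depend only on those in any other, and on $n$, $\Lambda$ and the Lipschitz constant of $\psi$.
\end{theorem}

Condition (1) is equivalent to the parabolic uniform rectifiability of the graph, and (3) is equivalent to the solvability of the $L^p$ Dirichlet problem for some $p<\infty$; see \cite{Ny97,HL01,BHMNa}. Since (1) does not involve $A$, solvability for one transversally independent operator implies solvability for all of them, and for their adjoints.

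The implication (2) $\implies$ (3) is known \cite{HW}, and we include a short proof. The other two implications are the following theorems.

\begin{theorem}[Regular implies CME]\label{th:suff}
If $\psi$ is a regular Lip(1,1/2) function, then CME holds for $H$ in $\Omega_\psi$.
\end{theorem}

\begin{theorem}[$A_\infty$ implies regular]\label{th:nec}
If $\psi$ is Lip(1,1/2) and the parabolic measure of $H$ in $\Omega_\psi$ is in $A_\infty$, then $\psi$ is regular.
\end{theorem}

The scheme for Theorem~\ref{th:nec} comes from the work of Bortz, Hidalgo-Palencia, Hofmann and Warta on the heat equation \cite{BHHW}. One runs a stopping time on the density of parabolic measure, lifts the boundary by the stopping-time distance, and proves that the lifted graph is regular, using the fact that above it the Green function is comparable to the distance to the original boundary. In \cite{BHHW} the last step ends with an appeal to \cite{BHMNa}, whose proof differentiates the equation in every direction. We can differentiate only in $x_0$. Three ingredients make up for this.
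\begin{itemize}
\item We measure flatness relative to the operator, comparing $\psi$ with functions $\theta(z)$ for which $x_0-\theta$ is a solution. By the parabolic Kato square root theorem \cite{AEN20}, a Carleson condition on the resulting $\beta$-numbers is equivalent to regularity, whatever the coefficients are.
\item These $\beta$-numbers are controlled by the oscillation of the single function $\partial_{x_0}v$, where $v$ is the Green function with pole at infinity.
\item The function $\partial_{x_0}v$ solves the \emph{adjoint} equation. Its square function is therefore controlled only with respect to adjoint parabolic measure, about which we assume nothing. We use that control to build a second graph, below the first, which is regular. Theorem~\ref{th:suff} applies to it, and shows that the contact set of the two graphs has large Lebesgue measure.
\end{itemize}

\subsection{Historical context}
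Lewis and Murray \cite{LM} proved that caloric measure is in $A_\infty$ above a regular graph; see also \cite{HL96}. Hofmann and Lewis \cite{HL01} treated coefficients whose derivatives satisfy Carleson conditions. The converse for the heat equation is due to Bortz, Hofmann, Martell and Nystr\"om \cite{BHMNa}, and it was taken beyond graphs in \cite{BHMNb,BHHW}. Bortz, Ferris, Hidalgo-Palencia and Hofmann \cite{BFHH} allowed coefficients whose space and time derivatives satisfy an $L^1$ Carleson condition, assuming solvability for both $H$ and $H^*$ when $A$ is not symmetric. For related recent work with constant coefficients, see \cite{BEFS,Ho}.

Transversally independent coefficients are not covered by these results, as they need not be continuous anywhere. Some hypothesis in the transversal direction is necessary even for a flat boundary \cite{CFK}. The closest result to Theorem~\ref{th:suff} is that of Auscher, Egert and Nystr\"om \cite{AEN18}, which is the case $\psi=0$. From that paper and its elliptic predecessor \cite{HKMP} we take the idea of correcting the function $x_0$ by resolvents of the tangential operator, with one corrector for $H$ and another for $H^*$. To our knowledge, neither Theorem~\ref{th:suff} nor Theorem~\ref{th:nec} was known for this class of operators when the boundary moves.

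Lifting a graph by a stopping-time distance goes back, in the parabolic setting, to \cite{BHHLN}, following \cite{DS}. Proposition~\ref{prop:beta} is an operator-adapted form of Dorronsoro's theorem \cite{Do}.

\subsection{Outline of the proof and the paper}
Section~\ref{sec:prelim} collects the known results that we use. Section~\ref{sec:flat} characterizes regular functions in terms of the operator. In Section~\ref{sec:cme} we prove Theorem~\ref{th:suff} by integrating by parts against an approximate Green function. In Section~\ref{sec:corona} we obtain a corona decomposition for parabolic measure from CME. Section~\ref{sec:lift} shows that the approximating graphs are regular, and Section~\ref{sec:proof} assembles the proofs.

\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Notation}
\begin{itemize}
\item We put $\|z\|=\max\{|x_1|,\dots,|x_{n-1}|,|t|^{1/2}\}$ and $Q_r(z)=\{z':\|z'-z\|<r\}$, so that $|Q_r(z)|\approx r^{n+1}$. Distances are parabolic, and Lip(1,1/2) means Lipschitz for this distance.
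\item $\D$ is the grid of products of a dyadic cube of side $\ell$ in $\R^{n-1}$ with a dyadic interval of length $\ell^2$. For $Q\in\D$ with side $\ell(Q)$ and center $z_Q$, we write $KQ=Q_{K\ell(Q)}(z_Q)$.
\item $\zeta_Q$ is a smooth cutoff, equal to $1$ on $2Q$ and supported in $3Q$, with $0\le\zeta_Q\le1$ and $|\nabla\zeta_Q|^2+|\partial_t\zeta_Q|\lesssim\ell(Q)^{-2}$.
\item $[z,s]_\vp=(\vp(z)+s,z)$ is the point at height $s$ above the graph of $\vp$.
\item $\nabla$ is the spatial gradient and $\partial_0=\partial_{x_0}$. Functions of $z$ are also viewed as $x_0$-independent functions on $\R^{n+1}$.
\item In families and sums, $r$ ranges over $2^{\Z}$. We set $a_r^*(z)=\sup_{Q_r(z)}|a_r|$ and $E_{z,r}(z')=r^{-n-1}e^{-c\|z-z'\|/r}$, with $c>0$ small.
\item Implicit constants depend only on $n$, $\Lambda$, Lipschitz constants, and the constants in the hypotheses.
\end{itemize}

\subsection{Geometric framework}
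A family $(a_r)$ of functions on $\R^n$ belongs to the class $\Car$ if
\[
\sum_{r\le\ell(Q)}\int_Q|a_r|^2\lesssim|Q|,\qquad Q\in\D.
\]
Splitting into annuli shows that $(\int|a_r|^2E_{z,r})^{1/2}$ is then in $\Car$ too.

We say that numbers $a_I$, indexed by a subfamily of $\D$, \emph{pack} if $\sum_{I\subset Q}a_I^2|I|\lesssim|Q|$ for all $Q\in\D$. For example, if $d\ge0$ is Lip(1,1/2), then
\begin{equation}\label{eq:dpack}
\text{the numbers }\ \frac1{\ell(I)}\Big(\fint_{2I}d^2\Big)^{1/2},\ \text{ for $I$ with } \inf_Id\lesssim\ell(I),\ \text{ pack}.
\end{equation}
Indeed, $\sum_{r\gtrsim d(z)}d(z)^2/r^2\lesssim1$ for each $z$.

We use the John--Nirenberg lemma in the following form \cite[Lemma IV.1.12]{DS}. The numbers $(a_I)_{I\in\D}$ pack if there are $M,c_0>0$ such that
\begin{equation}\label{eq:JN}
\Big|\Big\{z\in Q:\sum_{z\in I\subset Q}a_I^2\le M\Big\}\Big|\ge c_0|Q|,\qquad Q\in\D.
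\end{equation}

Let $\Dh$ be the Fourier multiplier $|\tau|^{1/2}$ in time. A Lip(1,1/2) function $\vp$ is \emph{regular} if $\Dh\vp$, which is defined modulo constants, belongs to BMO with respect to parabolic cubes. The following local form of this condition, in the spirit of \cite{St}, is proved in the Appendix.

\begin{lemma}[Local form of regularity]\label{lem:local}
Let $\vp$ be Lip(1,1/2), and set $\vp^Q=\zeta_Q(\vp-\vp(z_Q))$. Then $\vp$ is regular if and only if $\|\Dh\vp^Q\|_2^2\lesssim|Q|$ for all $Q\in\D$.
\end{lemma}

Let $\vp_r$ be the convolution of $\vp$ with an even smooth parabolic mollifier supported in $Q_r(0)$. Then $|\vp-\vp_r|\lesssim r$, $|\nabla\vp_r|\lesssim1$ and $|\partial_t\vp_r|\lesssim1/r$. If $\vp$ is regular, Plancherel's theorem applied to $\vp^Q$ gives
\begin{equation}\label{eq:moll}
(\vp-\vp_r)/r\in\Car,\qquad r\,\partial_t\vp_r\in\Car.
\end{equation}

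\subsection{PDE framework}
We use freely the interior estimates of Caccioppoli and Moser, and the time-directed Harnack inequality. Since $A$ is independent of $x_0$, the derivative $\partial_0u$ of a solution $u$ is again a solution.

Let $\omega^X$ be the parabolic measure of $H$ in $\Omega_\vp$, projected to $\R^n$. The next lemma summarizes the standard boundary theory \cite{FGS,FSY,Ny97}. That theory does not require symmetry of $A$; see \cite{HL01,AEN18,BFHH}. The objects $v$ and $\nu$ are obtained from the Green function and from $\omega^X$ by sending the pole to infinity along the points $X_{Q}$ below and normalizing. Then (b) is the Caffarelli--Fabes--Mortola--Salsa estimate with the backward Harnack inequality, (c) is the change of pole formula, and (d) is the comparison principle.

\begin{lemma}[Boundary estimates]\label{lem:bdry}
Let $\vp$ be Lip(1,1/2). There are $\gamma>0$, a doubling measure $\nu$ on $\R^n$, and a positive solution of $H^*v=0$ in $\Omega_\vp$ that vanishes continuously on $\partial\Omega_\vp$, with the following properties.
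\begin{enumerate}
\item[(a)] Solutions of $H$ or $H^*$ that vanish on a boundary ball satisfy scale-invariant $\gamma$-H\"older estimates up to the boundary. In particular, $1-\omega^{[z,s]_\vp}(Q_r(z))\lesssim(s/r)^\gamma$.
\item[(b)] $v([z,s]_\vp)\approx s^{-n}\nu(Q_s(z))$, and $v([z',s']_\vp)\lesssim v([z,s]_\vp)$ for $z'\in Q_s(z)$ and $s'\le s$.
\item[(c)] Let $Q\in\D$, $\ell=\ell(Q)$ and $X_Q=[z_Q+(0,100\ell^2),\ell]_\vp$. For Borel $E\subset Q$ we have $\omega^{X_Q}(E)\approx\nu(E)/\nu(Q)$. Moreover,
\[
\omega^{[z,s]_\vp}(E)\lesssim_K\nu(E)/\nu(Q)\qquad\text{if } z\in KQ \text{ and } \ell/K\le s\le K\ell.
\]
\item[(d)] Let $B$ be the parabolic ball of radius $R$ centered at $[z,0]_\vp$. If $w\ge0$ is a bounded subsolution of $H^*$ in $B\cap\Omega_\vp$ that vanishes continuously on $\partial\Omega_\vp$, then $w\lesssim(\sup w)\,v/v([z,R]_\vp)$ in $cB\cap\Omega_\vp$.
\end{enumerate}
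The same holds with $H$ and $H^*$ interchanged and time reversed.
\end{lemma}

We say that \emph{parabolic measure is in $A_\infty$} if $\nu(E)/\nu(Q)\lesssim(|E|/|Q|)^\kappa$ for some $\kappa>0$, all cubes $Q$ and all Borel $E\subset Q$. By (c), this is the usual uniform $A_\infty$ condition for $\omega^{X_Q}$ on $Q$. Since $\nu$ is doubling, it is equivalent \cite{CF} to the following: for every $\varepsilon>0$ there is $\varepsilon'>0$ such that
\begin{equation}\label{eq:Ainf}
\nu(E)<\varepsilon'\nu(Q)\implies|E|<\varepsilon|Q|,\qquad E\subset Q\in\D.
\end{equation}

\begin{lemma}[The vertical derivative of the Green function]\label{lem:U}
The function $U=\partial_0v$ solves $H^*U=0$, and
\[
U([z,s]_\vp)\approx\frac{v([z,s]_\vp)}{s}\approx\frac{\nu(Q_s(z))}{|Q_s(z)|}.
\]
\end{lemma}

\begin{proof}
For $h>0$, the function $w=(v-v(\cdot+he_0))_+$ is a subsolution of $H^*$ that vanishes on $\partial\Omega_\vp$. By (a) and (b), $w\lesssim(h/R)^\gamma v([0,R]_\vp)$ on the ball $B$ of radius $R\gg h$ centered at $[0,0]_\vp$. By (d), $w\lesssim(h/R)^\gamma v$ on $cB$. Letting $R\to\infty$ gives $w=0$, so $U\ge0$.

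The upper bound follows from the estimates of Caccioppoli and Moser, together with (b). For the lower bound, let $z'=z+(0,s^2)$. By (a) and (b), there is a fixed $\tau>0$ with $v([z',\tau s]_\vp)\le\frac12v([z',s]_\vp)$. Hence $U\ge v([z',s]_\vp)/2s$ at some point $[z',s']_\vp$ with $\tau s\le s'\le s$. A Harnack chain running backward in time transfers this bound to $[z,s]_\vp$.
\end{proof}

We turn to the tangential operator. Let $M=(A_{ji})_{1\le i,j\le n-1}$, $\bb=(A_{0j})_{1\le j\le n-1}$ and $\M=-\partial_t-\dv_xM\nabla_x$. For a function $\theta$ on $\R^n$,
\begin{equation}\label{eq:tang}
H^*(x_0-\theta)=-(\M\theta+\dv\bb).
\end{equation}

\begin{lemma}[Resolvents]\label{lem:res}
Let $p\in\{2,\infty\}$ and $g,G\in L^p(\R^n)$. The equation $(1+r^2\M)y=g+r\dv G$ has a unique weak solution $y\in L^p$. It satisfies $\|y\|_p\lesssim\|g\|_p+\|G\|_p$ and
\[
\fint_{Q_r(z)}\big(y^2+r^2|\nabla y|^2\big)\lesssim\int(g^2+|G|^2)E_{z,r}.
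\]
Writing $y=P_rg$ when $G=0$, we also have $|P_r^ng(z)|\lesssim\int|g|E_{z,r}$.
\end{lemma}

\begin{proof}
Testing with $y\exp(-c|x-x'|/r-c|t-t'|/r^2)$, for small $c$, gives the weighted estimate centered at $(x',t')$. Existence and uniqueness follow from it, and Moser's estimate gives the $L^\infty$ bound. The kernel of $P_r^n$ is $c_nr^{-2n}s^{n-1}e^{-s/r^2}\Gamma$, where $\Gamma$ is the fundamental solution of $\M$ and $s$ is the elapsed time. The last estimate thus follows from Aronson's bound $\Gamma\lesssim s^{-(n-1)/2}e^{-c|x-x'|^2/s}$ \cite{Ar}.
\end{proof}

\begin{theorem}[Parabolic Kato theorem, {\cite[Theorem 2.6]{AEN20}}]\label{th:kato}
The operator $\M$ is maximal accretive in $L^2(\R^n)$. The domain of $\sqrt\M$ is $\{f\in L^2:\nabla f,\ \Dh f\in L^2\}$, and $\|\sqrt\M f\|_2\approx\|\nabla f\|_2+\|\Dh f\|_2$.
\end{theorem}

Together with the quadratic estimates for maximal accretive operators \cite[Chapters 6 and 7]{Ha}, this gives
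\begin{equation}\label{eq:kato}
\sum_r r^{-2}\|f-P_rf\|_2^2\approx\|\nabla f\|_2^2+\|\Dh f\|_2^2,\qquad f\in L^2(\R^n),
\end{equation}
where each side is finite if the other is. A dyadic sum may replace the integral in $dr/r$, because $\|f-P_rf\|_2\approx\|f-P_sf\|_2$ when $r\approx s$.

\section{Flatness relative to the operator}\label{sec:flat}

\subsection{Approximate solutions}
Let $\vp$ be Lip(1,1/2). We define $\Theta_r$ and $e_r$ by
\begin{equation}\label{eq:Theta}
\Theta_r+r^2(\M\Theta_r+\dv\bb)=\vp,\qquad e_r=(\vp-\Theta_r)/r.
\end{equation}
Precisely, $\Theta_r=\vp_r+y$, where $y$ is the bounded solution of
\[
(1+r^2\M)y=\vp-\vp_r+r^2\partial_t\vp_r+r^2\dv(M\nabla\vp_r-\bb).
\]
By Lemma~\ref{lem:res},
\begin{equation}\label{eq:ebdd}
|e_r|\lesssim1,\qquad\fint_{Q_r(z)}|\nabla\Theta_r|^2\lesssim1,\qquad\M\Theta_r+\dv\bb=e_r/r.
\end{equation}

\begin{proposition}[Regularity in terms of resolvents]\label{prop:e}
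The function $\vp$ is regular if and only if $(e_r)\in\Car$.
\end{proposition}

\begin{proof}
Fix $Q\in\D$, and write $\ell=\ell(Q)$ and $\zeta=\zeta_Q$. Subtracting a constant, we may assume that $\vp(z_Q)=0$. Let $\chi\in L^2$ solve
\[
(\ell^{-2}+\M)\chi=-\dv(\zeta\bb+\vp M\nabla\zeta).
\]
The field on the right is bounded and supported in $3Q$. Testing with $\chi$, and with its Hilbert transform in time, we get
\[
\ell^{-1}\|\chi\|_2+\|\nabla\chi\|_2+\|\Dh\chi\|_2\lesssim|Q|^{1/2}.
\]
Set $f=\zeta\vp-\chi$, and let $r\le\ell$. The product rule and \eqref{eq:Theta} give
\begin{multline*}
(1+r^2\M)(\zeta\Theta_r-\chi)=f+r^2\big(\ell^{-2}\chi+\bb\cdot\nabla\zeta-\Theta_r\partial_t\zeta-M\nabla\Theta_r\cdot\nabla\zeta\big)\\
+r\dv\big(r^2e_rM\nabla\zeta\big).
\end{multline*}
By \eqref{eq:ebdd} and Lemma~\ref{lem:res}, $\|\zeta\Theta_r-\chi-P_rf\|_2\lesssim r^2\ell^{-1}|Q|^{1/2}$. Since $\zeta\Theta_r-\chi=f-r\zeta e_r$, this says that
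\[
\big\|r^{-1}(f-P_rf)-\zeta e_r\big\|_2\lesssim(r/\ell)|Q|^{1/2}.
\]
For $r>\ell$ we use instead $\|f-P_rf\|_2\lesssim\|f\|_2\lesssim\ell|Q|^{1/2}$. Therefore \eqref{eq:kato} yields
\[
\sum_{r\le\ell}\|\zeta e_r\|_2^2+|Q|\approx\|\Dh\vp^Q\|_2^2+|Q|,
\]
and Lemma~\ref{lem:local} finishes the proof.
\end{proof}

\begin{lemma}[Approximate solutions above a regular graph]\label{lem:h}
Let $\psi$ be regular, and put $\lambda=x_0-\psi(z)$. For each $r$ there is a function $h_r$, with $h_r-x_0$ independent of $x_0$, such that $H^*h_r=R_r/r$ and
\[
|h_r-\lambda|\lesssim r,\qquad\fint_{Q_r(z)}|\nabla h_r|^2\lesssim1.
\]
Moreover, setting $w_r=h_r-h_{r/2}$,
\[
(h_r-\lambda)/r,\quad R_r^*,\quad w_r^*/r,\quad|\nabla w_r|\quad\text{all belong to }\Car.
\]
There are functions $\tilde h_r$ and $\tilde R_r$ with the same properties for $H$.
\end{lemma}

\begin{proof}
Take $\vp=\psi$ above, and set
\[
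h_r=x_0-\Theta_r+r\sum_{j=1}^nP_r^je_r=\lambda+r\sum_{j=0}^nP_r^je_r.
\]
Since $r^2\M P_r=1-P_r$, \eqref{eq:tang} and \eqref{eq:ebdd} give $R_r=-P_r^ne_r$. The bounds for $h_r$ and $R_r$ follow from Proposition~\ref{prop:e} and Lemma~\ref{lem:res}. In fact, the supremum of $|R_r|$ over $Q_{4r}(z)$ is in $\Car$.

Next, $w_r/r\in\Car$ and $\M w_r=(R_r-2R_{r/2})/r$. The estimates of Moser and Caccioppoli for this equation give the bounds for $w_r^*$ and $\nabla w_r$. For $H$, we reverse time.
\end{proof}

\subsection{Adapted $\beta$-numbers}
For $I\in\D$, define
\[
\beta_\vp(I)=\inf\Big\{\frac1{\ell(I)}\Big(\fint_{2I}|\vp-\theta|^2\Big)^{1/2}:\ \M\theta+\dv\bb=0\text{ in }2I\Big\}.
\]
Suppose that $\M\theta_0+\dv\bb=g+\dv G$ in $2I$. Subtracting the solution with this right-hand side and with zero lateral and terminal values, we obtain from the energy inequality that
\begin{equation}\label{eq:correct}
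\beta_\vp(I)^2\lesssim\fint_{2I}\Big(\frac{|\vp-\theta_0|^2}{\ell(I)^2}+\ell(I)^2g^2+|G|^2\Big).
\end{equation}

\begin{proposition}[Regularity in terms of adapted $\beta$-numbers]\label{prop:beta}
Let $\vp$ be Lip(1,1/2). Then $\beta_\vp\lesssim1$, and $\vp$ is regular if and only if the numbers $\beta_\vp(I)$, $I\in\D$, pack.
\end{proposition}

\begin{proof}
Let $r=\ell(I)$. Taking $\theta_0=\Theta_r$ in \eqref{eq:correct} gives $\beta_\vp(I)^2\lesssim\fint_{2I}e_r^2$. By \eqref{eq:ebdd} and Proposition~\ref{prop:e}, this proves the bound and one implication.

For the other, let $I_j$ be the $j$-th ancestor of $I$, and put $m_j=\fint_{2I_j}e_r^2$. If $\theta$ is admissible for $\beta_\vp(I_{j+1})$, then $y=\Theta_r-\theta$ solves $(1+r^2\M)y=\vp-\theta$ in $2I_{j+1}$. We test with $y$ times the square of a cutoff adapted to $2I_j\subset2I_{j+1}$, and find
\[
\int_{2I_j}y^2\lesssim\int_{2I_{j+1}}|\vp-\theta|^2+4^{-j}\int_{2I_{j+1}}y^2.
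\]
As $re_r=(\vp-\theta)-y$, it follows that
\[
m_j\le C4^j\beta_\vp(I_{j+1})^2+C4^{-j}m_{j+1}.
\]
The $m_j$ are bounded, so iteration gives $m_0\lesssim\sum_{j\ge1}2^{-j}\beta_\vp(I_j)^2$. If $\beta_\vp$ packs, then $\sum_{I\subset Q}\beta_\vp(I_j)^2|I|\lesssim(1+j)|Q|$, because $\beta_\vp\lesssim1$. Hence $(e_r)\in\Car$, and $\vp$ is regular.
\end{proof}

\subsection{Big pieces and approximating graphs}
The definition of $\beta$ gives
\begin{equation}\label{eq:betalip}
\beta_\vp(I)\le\beta_{\tilde\vp}(I)+\frac1{\ell(I)}\Big(\fint_{2I}|\vp-\tilde\vp|^2\Big)^{1/2}.
\end{equation}
This recovers the familiar stability of regularity under big pieces.

\begin{lemma}[Big pieces]\label{lem:bp}
Let $\vp$ be Lip(1,1/2). Suppose that for each $Q\in\D$ there is a regular Lip(1,1/2) function $\tilde\vp$, with uniform constants, such that $|Q\cap\{\vp=\tilde\vp\}|\gtrsim|Q|$. Then $\vp$ is regular.
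\end{lemma}

\begin{proof}
Let $E=Q\cap\{\vp=\tilde\vp\}$, so that $|\vp-\tilde\vp|\lesssim\dist(\cdot,E)$. By \eqref{eq:betalip}, \eqref{eq:dpack} and Proposition~\ref{prop:beta},
\[
\int_E\sum_{z\in I\subset Q}\beta_\vp(I)^2\,dz\lesssim|Q|.
\]
Chebyshev's inequality gives \eqref{eq:JN}, so $\beta_\vp$ packs.
\end{proof}

Given a nonempty compact set $F\subset\R^n$, we call $I\in\D$ \emph{far from $F$} if $\dist(z_I,F)\ge4\ell(I)$, and \emph{near $F$} otherwise. Dyadic subcubes of far cubes are far.

\begin{lemma}[Lifting and lowering a graph]\label{lem:lift}
Let $\vp$ be Lip(1,1/2), let $F$ be compact and nonempty, and put $D=\dist(\cdot,F)$. There are Lip(1,1/2) functions $\vp^\pm$, with $D\le\pm(\vp^\pm-\vp)\lesssim D$, such that the following hold.
\begin{enumerate}
\item[(a)] If $I$ is far from $F$, then $\vp^\pm$ agrees on $2I$ with a regular function, with uniform constants. The numbers $\beta_{\vp^\pm}(I)$, for $I$ far from $F$, pack.
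\item[(b)] If the numbers $\beta_\vp(I)$, for $I$ near $F$, pack, then $\vp^\pm$ is regular.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\{\phi_J\}$ be a partition of unity associated with the parabolic Whitney cubes $J$ of $\R^n\setminus F$. For a large constant $C$, set $\vp^\pm=\vp$ on $F$, and
\[
\vp^\pm=\sum_J\big(\vp(z_J)\pm C\ell(J)\big)\phi_J\qquad\text{off }F.
\]
These functions are Lip(1,1/2) and satisfy the stated inequalities. Also $|\partial_t\vp^\pm|\lesssim1/D$ off $F$.

If $I$ is far, then $D\ge\ell(I)$ on $3I$. So $(\vp^\pm)^I$ is $O(\ell(I))$, and its time derivative is $O(1/\ell(I))$. Its half time derivative is therefore bounded, which gives the first part of (a). The second part follows by applying Proposition~\ref{prop:beta} in each maximal far subcube of a given cube. Part (b) follows from (a), \eqref{eq:betalip}, \eqref{eq:dpack} and Proposition~\ref{prop:beta}.
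\end{proof}

\section{CME holds above regular graphs}\label{sec:cme}

\begin{proof}[Proof of Theorem~\ref{th:suff}]
Let $Hu=0$ in $\Omega_\psi$, with $|u|\le1$. Fix $Q\in\D$, and write $\ell=\ell(Q)$, $\zeta=\zeta_Q$ and $f=u^2\zeta^2$. Then
\begin{equation}\label{eq:f}
\partial_tf=\dv(\zeta^2A\nabla u^2)-2\zeta^2A\nabla u\cdot\nabla u-A\nabla u^2\cdot\nabla\zeta^2+u^2\partial_t\zeta^2.
\end{equation}
All the functions paired below are locally bounded and locally in $L^2_tH^1$, with time derivatives locally in $L^2_tH^{-1}+L^1$. The product rules in time are therefore justified by mollification in $t$. We use the notation of Lemma~\ref{lem:h}.

\textbf{Step 1: an approximate Green function.}
Choose a smooth function $\eta$ with $\eta=0$ on $(-\infty,1]$, $\eta=1$ on $[2,\infty)$, and $\int s\,\eta'(s)\,ds=0$. It is not monotone. For a large constant $K$, put
\[
\rho_r=x_0-\psi_r,\qquad\eta_r=\eta\Big(\frac{\rho_r}{Kr}\Big),\qquad\Phi_r=\eta_r-\eta_{2r}.
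\]
Both $\Phi_r$ and the derivatives of $\eta_r$ are supported in the layer $L_r=\{Kr/2\le\lambda\le5Kr\}$. The moment condition gives
\begin{equation}\label{eq:moment}
\int\Phi_r\,dx_0=\psi_{2r}-\psi_r.
\end{equation}
Fix a dyadic $r_0\ll\ell$. From now on, sums run over $r_0\le r\le\ell$. Define
\[
g=\sum_rh_r\Phi_r.
\]
On $\{5Kr_0\le\lambda\le K\ell/2\}$ we have $\sum_r\Phi_r=1$, and hence $|g-\lambda|\le C\lambda/K$, with $C$ independent of $K$. We fix $K$ so that $g\ge\lambda/2$ on this set. Everywhere, $|g|\lesssim\lambda$, and $\nabla g$ has bounded $L^2$ averages on Whitney boxes.

Let $X$ be the integral of $\zeta^2|\nabla u|^2\lambda$ over $\bigcup_rL_r$, which is finite. It suffices to show that $X\lesssim|Q|$, uniformly in $r_0$. By Caccioppoli's inequality, each single layer contributes $O(|Q|)$ to $X$. Testing \eqref{eq:f} with $g$, we therefore obtain
\begin{equation}\label{eq:XI}
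X\lesssim|Q|+|\mathcal I|,\qquad\mathcal I=\langle\partial_tf,g\rangle+\int A\nabla f\cdot\nabla g.
\end{equation}
Here the terms in which a derivative falls on $\zeta$ have been bounded by the integral of $(|\nabla g|+\lambda|\nabla u|)/\ell+\lambda/\ell^2$ over $\{z\in3Q,\ 0<\lambda\le5K\ell\}$, which is $O(|Q|)$.

\textbf{Step 2: acceptable terms.}
Set
\[
N_r(z)^2=r\int\mathbf 1_{L_r}\zeta^2|\nabla u|^2\,dx_0+(r/\ell)^2\mathbf 1_{3Q}(z).
\]
Then
\[
\sum_r\int N_r^2\lesssim X+|Q|,\qquad\fint_{Q_r(z)}N_r^2\lesssim1,\qquad\int\mathbf 1_{L_r}|\nabla f|\,dx_0\lesssim N_r.
\]
Call a family of numbers $T_r$ \emph{acceptable} if $\sum_r|T_r|\lesssim|Q|+(|Q|X)^{1/2}$. By the Cauchy--Schwarz inequality, the following are acceptable:
\begin{equation}\label{eq:acc}
\int_{3Q}|a_ra_r'|,\qquad\int|a_r|N_r,\qquad\int|c_r|\,|b_r|\,N_r.
\end{equation}
Here $a_r,a_r',c_r^*\in\Car$ and $\fint_{Q_r(z)}b_r^2\lesssim1$. For the last one, work on each cube of side $r/2$ separately. We shall write $\mathcal I$ as $O(|Q|)$ plus sums of acceptable terms. By \eqref{eq:XI}, this will finish the proof.

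\textbf{Step 3: summation by parts in the scale.}
Define the bilinear form
\[
\mathcal B(h,\phi)=\int\big(-fh\,\partial_t\phi-fA\nabla\phi\cdot\nabla h+hA\nabla f\cdot\nabla\phi\big).
\]
Testing $H^*h_r=R_r/r$ with $f\Phi_r$ gives
\[
\mathcal I=\sum_r\int f\Phi_r\frac{R_r}r+\sum_r\mathcal B(h_r,\eta_r-\eta_{2r}).
\]
By \eqref{eq:moment}, $|\int f\Phi_r\,dx_0|\lesssim rN_r+|\psi_{2r}-\psi_r|\mathbf 1_{3Q}$. So the terms of the first sum are acceptable, by \eqref{eq:moll}. The second sum equals
\[
\mathcal B(h_{r_0},\eta_{r_0})-\mathcal B(h_\ell,\eta_{2\ell})+\sum_{r>r_0}\mathcal B(w_r,\eta_r).
\]
Each of the two end terms is an integral over a single layer, and is $O(|Q|)$. In $\mathcal B(w_r,\eta_r)$, the first and third terms are bounded by a constant times
\[
\int_{3Q}\frac{|w_r|}r\big(r|\partial_t\psi_r|+N_r\big),
\]
which is acceptable. Since $A$, $\nabla\rho_r$ and $\nabla w_r$ do not depend on $x_0$, the second term is $-T_r$, where
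\[
T_r=\int_{\R^n}F_r\,A\nabla\rho_r\cdot\nabla w_r,\qquad F_r=\int f\,\partial_0\eta_r\,dx_0.
\]
It remains to show that $T_r$ is acceptable. We drop the index $r$.

\textbf{Step 4: the derivatives of $F$.}
The function $F$ is bounded and supported in $3Q$, and
\[
\nabla F=\int(\nabla_xf+\partial_0f\,\nabla\psi_r)\,\partial_0\eta_r\,dx_0,\qquad\text{so that}\quad|\nabla F|\lesssim N/r.
\]
Let $Y=Y(z)$ be bounded, with $\nabla Y\in L^2_{\rm loc}$. Testing \eqref{eq:f} with $Y\partial_0\eta_r$, we find
\begin{equation}\label{eq:Ft}
|\langle\partial_tF,Y\rangle|\lesssim\int\frac Nr\Big(|\nabla Y|+\frac{|Y|}r\Big)+\int\frac{N^2}{r^2}|Y|+\int_{3Q}|\partial_t\psi_r|\frac{|Y|}r.
\end{equation}

\textbf{Step 5: the second corrector.}
Write $\rho=\tilde h+y$. The function $y$ is independent of $x_0$. By Lemma~\ref{lem:h} and \eqref{eq:moll},
\[
|y|\lesssim r,\qquad y/r\in\Car,\qquad\fint_{Q_r(z)}|\nabla y|^2\lesssim1.
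\]
We test $H\tilde h=\tilde R/r$ with $Fw$. We also test $H^*w=S/r$, where $S=R_r-2R_{r/2}$, with $Fy$. Both are equations on $\R^n$, and they give
\begin{align*}
\int FA\nabla\tilde h\cdot\nabla w&=-\langle\partial_t\tilde h,Fw\rangle-\int wA\nabla\tilde h\cdot\nabla F+\int Fw\frac{\tilde R}r,\\
\int FA\nabla y\cdot\nabla w&=\langle\partial_tw,Fy\rangle-\int yA\nabla F\cdot\nabla w+\int Fy\frac Sr.
\end{align*}
The left-hand sides add up to $T$. The four integrals on the right are of the types in \eqref{eq:acc}; for the first we take $c=w/r$ and $b=|\nabla\tilde h|$.

The two time derivatives combine. Indeed, $\partial_t\tilde h=-\partial_t\psi_r-\partial_ty$, so
\[
-\langle\partial_t\tilde h,Fw\rangle+\langle\partial_tw,Fy\rangle=\int Fw\,\partial_t\psi_r-\langle\partial_tF,yw\rangle.
\]
The integral on the right is acceptable. By \eqref{eq:Ft},
\[
|\langle\partial_tF,yw\rangle|\lesssim\int N|\nabla w|+\int\frac{|w|}r\big(|\nabla y|+1+N\big)N+\int_{3Q}\frac{|w|}r\,r|\partial_t\psi_r|.
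\]
These terms are again of the types in \eqref{eq:acc}. Thus $T_r$ is acceptable, and the proof is complete.
\end{proof}

\section{The corona decomposition for parabolic measure}\label{sec:corona}

In this section, $\nu$ is the measure of Lemma~\ref{lem:bdry} for $H$ in $\Omega_\psi$, and $\vartheta(Q)=\nu(Q)/|Q|$. The next proposition is due to Hofmann and Warta \cite{HW}, following \cite{KKiPT,DPP}. We prove it with the oscillating solutions and random signs of \cite{GMT,BHHW}. Transversal independence lets us detect the oscillation along a vertical segment.

\begin{proposition}[CME implies $A_\infty$]\label{prop:corona}
If CME holds for $H$ in $\Omega_\psi$, then parabolic measure is in $A_\infty$.
\end{proposition}

\begin{proof}
\textbf{Step 1: oscillating solutions.}
Let $\varepsilon>0$ be small. For $R\in\D$, let $\LD(R)$ be the family of maximal dyadic subcubes with $\vartheta<\varepsilon\vartheta(R)$. Put
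\[
E_R=R\setminus\bigcup_{Q\in\LD(R)}Q,\qquad u_R(X)=\omega^X(E_R).
\]
Then $\nu(R\setminus E_R)\le\varepsilon\nu(R)$. For small $\tau$, parts (a) and (c) of Lemma~\ref{lem:bdry} give
\[
u_R([z_R,\tau\ell(R)]_\psi)\ge1-C\tau^\gamma-C(\tau)\varepsilon.
\]
Applying (c) to an ancestor of $R$ of side about $\ell(R)/\tau$, and using that $\nu$ is doubling, we see that $u_R([z_R,\ell(R)/\tau]_\psi)\le1/4$ if $\tau$ is small.

We fix $\tau$, and then $\varepsilon$, so that these two values differ by at least $1/2$. Then $|\partial_0u_R|\gtrsim1/\ell(R)$ somewhere on the vertical segment between the two points. As $\partial_0u_R$ is a solution, Moser's estimate gives a constant $K$ with
\begin{equation}\label{eq:osc}
\int_{KR}\int_0^{K\ell(R)}|\nabla u_R([z,s]_\psi)|^2s\,ds\,dz\gtrsim|R|.
\end{equation}

\textbf{Step 2: packing.}
Fix $Q_0\in\D$. Let $\mathcal T$ be the smallest family that contains $Q_0$, and contains $\LD(R)$ whenever it contains $R$. The sets $E_R$, $R\in\mathcal T$, are disjoint. So every finite sum $\sum\pm u_R$ is a solution bounded by $1$. We apply CME to it, average over the signs, and use \eqref{eq:osc}. This gives
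\[
\sum_{R\in\mathcal T}|R|\le C|Q_0|.
\]

\textbf{Step 3: conclusion.}
For $m\ge1$, the points that lie in more than $m$ cubes of $\mathcal T$ form a set of measure at most $C|Q_0|/m$. If $z\in Q_0$ is not in this set, then by doubling, $\vartheta(Q)\ge(c\varepsilon)^m\vartheta(Q_0)$ for all dyadic $Q$ with $z\in Q\subset Q_0$. Differentiating $\nu$, we obtain
\[
\frac{\nu(E)}{\nu(Q_0)}\ge(c\varepsilon)^m\Big(\frac{|E|}{|Q_0|}-\frac Cm\Big),\qquad E\subset Q_0.
\]
This implies \eqref{eq:Ainf}.
\end{proof}

We shall need only the first tree of a stopping time that has both a high and a low density condition.

\begin{lemma}[A set of comparable density]\label{lem:tree}
Suppose that parabolic measure is in $A_\infty$. Let $Q_0\in\D$, and normalize $v$ and $\nu$ so that $\vartheta(Q_0)=1$. There is a compact set $F\subset Q_0$, with $|F|\ge|Q_0|/2$, such that for every $K\ge1$,
\[
\partial_0v([z,s]_\psi)\approx_K1\qquad\text{whenever }\dist(z,F)\le s\le K\ell(Q_0),\ s>0.
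\]
\end{lemma}

\begin{proof}
The maximal dyadic subcubes of $Q_0$ with $\vartheta>m$ have total Lebesgue measure at most $|Q_0|/m$. Those with $\vartheta<1/m$ have total $\nu$-measure at most $\nu(Q_0)/m$, and hence small Lebesgue measure by \eqref{eq:Ainf}. Fix $m$ large, and let $F$ be a large compact subset of what remains. By doubling, $\nu(Q_s(z))\approx_K|Q_s(z)|$ in the stated range. Now apply Lemma~\ref{lem:U}.
\end{proof}

\section{The approximating graphs are regular}\label{sec:lift}

\begin{proposition}[Regularity of the lifted graph]\label{prop:lift}
Suppose that the parabolic measure of $H$ in $\Omega_\psi$ is in $A_\infty$. Let $Q_0$ and $F$ be as in Lemma~\ref{lem:tree}, and let $\vp=\psi^+$ be the lift of $\psi$ relative to $F$ given by Lemma~\ref{lem:lift}. Then $\vp$ is regular, with constants independent of $Q_0$.
\end{proposition}

\begin{proof}
We verify the hypothesis of Lemma~\ref{lem:bp} for $\vp$ and a given $Q\in\D$. Write $\ell=\ell(Q)$, $D=\dist(\cdot,F)$ and $U=\partial_0v$.

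If $Q$ has a subcube of side $\ell/64$ that is far from $F$, we are done by Lemma~\ref{lem:lift}(a). This is the case when $Q$ is far from $F$, and also when $\ell\ge64\ell(Q_0)$. So we may assume that $Q$ is near $F$ and that $\ell<64\ell(Q_0)$. Since $D\le\vp-\psi\lesssim D$, Lemma~\ref{lem:tree} gives, for every fixed $K$,
\begin{equation}\label{eq:U1}
U([z,s]_\vp)\approx_K1,\qquad z\in KQ,\quad0<s\le K\ell.
\end{equation}

\textbf{Step 1: a square function estimate for adjoint parabolic measure.}
Let $\hat v$ and $\hat\nu$ be given by Lemma~\ref{lem:bdry} for the operator $H^*$ in $\Omega_\vp$, so that $H\hat v=0$. Let $K_1$ be a large constant, to be fixed in Step 2. Define
\[
S(y)^2=\iint_{\|z-y\|<4s,\ s<K_1\ell}|\nabla U([z,s]_\vp)|^2\,s^{-n}\,dz\,ds,\qquad y\in Q.
\]
We claim that
\begin{equation}\label{eq:S}
\int_QS^2\,d\hat\nu\lesssim\hat\nu(Q).
\end{equation}

For small $\epsilon>0$, take a smooth cutoff $\xi\ge0$ that equals $1$ on
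\[
\{[z,s]_\vp:z\in5K_1Q,\ \epsilon\le s\le K_1\ell\}.
\]
We choose it supported in a fixed enlargement of this set, within $\{s\ge\epsilon/2\}$. We also require that $|\nabla\xi|^2+|\partial_t\xi|$ be $O(\epsilon^{-2})$ for $s\le\epsilon$, and $O(\ell^{-2})$ for $s>\epsilon$.

Test $H^*(U^2)=-2A\nabla U\cdot\nabla U$ with $\hat v\xi$, test $H\hat v=0$ with $U^2\xi$, and subtract. Using \eqref{eq:U1}, we get
\[
\int|\nabla U|^2\hat v\,\xi\lesssim\int\hat v\,|\partial_t\xi|+\big(\hat v|\nabla U|+|\nabla\hat v|\big)|\nabla\xi|.
\]
By Caccioppoli's inequality and Lemma~\ref{lem:bdry}(b), a Whitney box at height $s$ above $z$ contributes at most
\[
C\sup\big(s|\nabla\xi|+s^2|\partial_t\xi|\big)\,\hat\nu(Q_s(z))
\]
to the right-hand side. These contributions add up to $O(\hat\nu(Q))$. We let $\epsilon\to0$. Since $\hat v([z,s]_\vp)\approx s^{-n}\hat\nu(Q_{4s}(z))$, Fubini's theorem gives \eqref{eq:S}.

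By \eqref{eq:S}, there is a compact set $F'\subset Q$ with
\begin{equation}\label{eq:Fprime}
\hat\nu(F')\ge\tfrac12\hat\nu(Q),\qquad S\lesssim1\ \text{ on }F'.
\end{equation}
We do not yet know that $F'$ has positive Lebesgue measure.

Put $D'=\dist(\cdot,F')$. Suppose that $s\ge D'(z)$ and $y\in Q_s(z)$, and let $y'$ be a point of $F'$ nearest to $y$. Then $\|z-y'\|<4s$. Averaging over $y$, we deduce from \eqref{eq:Fprime} that
\begin{equation}\label{eq:saw}
\int_{2R}\int_{D'(z)<s<K_1\min(\ell,\ell(R))}|\nabla U([z,s]_\vp)|^2\,s\,ds\,dz\lesssim|R|,\qquad R\in\D.
\end{equation}

\textbf{Step 2: the oscillation of $U$ controls the $\beta$-numbers.}
Let $I\in\D$ be near both $F$ and $F'$, with $r=\ell(I)\le\ell$. Put $d=D+D'$, so that $d\lesssim r$ on $2I$. We claim that
\begin{equation}\label{eq:betaU}
\beta_\vp(I)^2\lesssim\fint_{2I}\Big(\frac{d(z)^2}{r^2}+\int_{d(z)}^{K_1r}\frac sr\,|\nabla U([z,s]_\vp)|^2\,s\,ds\Big)dz.
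\end{equation}
By \eqref{eq:betalip}, it suffices to prove this for $\beta_\psi(I)$.

Choose an interval $J$ of length $r$ such that the box $B=J\times2I$ consists of points $[z,s]_\vp$ with $d(z)+r\le s\le K_1r$. This is possible for a constant $K_1$ that depends only on $n$ and the Lipschitz constant of $\psi$, and it fixes $K_1$. Set
\[
U_0=\fint_BU\approx1,\qquad a^2=r^2\fint_B|\nabla U|^2,\qquad\theta_0(z)=\fint_J\Big(x_0-\frac{v(x_0,z)}{U_0}\Big)dx_0.
\]
The number $a^2$ is bounded by a constant times the right-hand side of \eqref{eq:betaU}. The parabolic Poincar\'e inequality for solutions gives $\fint_B|U-U_0|^2\lesssim a^2$.

Because $A$ is independent of $x_0$, the equation $H^*v=0$ can be written as
\[
\M v=\dv_x(\bb U)+\mathbf c\cdot\nabla U,\qquad\mathbf c=(A_{j0})_{0\le j\le n-1}.
\]
Averaging over $J$, we obtain
\[
\M\theta_0+\dv\bb=\dv\Big(\bb\fint_J\Big(1-\frac U{U_0}\Big)dx_0\Big)-\frac1{U_0}\fint_J\mathbf c\cdot\nabla U\,dx_0.
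\]
So \eqref{eq:correct} gives
\[
\beta_\psi(I)^2\lesssim a^2+r^{-2}\fint_{2I}|\theta_0-\psi|^2.
\]

To estimate $\theta_0-\psi$, fix $z\in2I$ and put $p=\vp(z)+d(z)$. For $x_0\in J$,
\[
x_0-\frac{v(x_0,z)}{U_0}-\psi(z)=\Big(p-\psi(z)-\frac{v(p,z)}{U_0}\Big)+\int_p^{x_0}\Big(1-\frac{U(y,z)}{U_0}\Big)dy.
\]
The first bracket is $O(d(z))$. Indeed, $0\le p-\psi(z)\lesssim d(z)$, and $v(p,z)\lesssim p-\psi(z)$ by Lemma~\ref{lem:U} and \eqref{eq:U1}. In the integral we use
\[
|U(y,z)-U_0|\le|U(x_0,z)-U_0|+\int_y^{x_0}|\partial_0U|.
\]
It follows that
\[
|\theta_0(z)-\psi(z)|\lesssim d(z)+r\fint_J|U-U_0|\,dx_0+\int_{d(z)}^{K_1r}s\,|\partial_0U([z,s]_\vp)|\,ds.
\]
The Cauchy--Schwarz inequality now yields \eqref{eq:betaU}.

\textbf{Step 3: a regular graph below $\vp$.}
Let $\vp'=\vp^-$ be the function of Lemma~\ref{lem:lift}, this time relative to $F'$. Thus $\vp'\le\vp$, with equality on $F'$. We claim that $\vp'$ is regular. By Lemma~\ref{lem:lift}(b), we must show that the numbers $\beta_\vp(I)$, for $I$ near $F'$, pack. There are three kinds of such cubes.
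\begin{itemize}
\item Those with $\ell(I)>\ell$ are bounded in number in each generation, because $F'\subset Q$. They pack since $\beta_\vp\lesssim1$.
\item Those far from $F$ pack by Lemma~\ref{lem:lift}(a), since $\vp=\psi^+$.
\item The others satisfy \eqref{eq:betaU}. Its first term packs by \eqref{eq:dpack}. Its second term packs by \eqref{eq:saw}, since $d\ge D'$ and $\sum_{r\ge s/K_1}s/r\lesssim1$.
\end{itemize}
So $\vp'$ is regular, with constants that do not depend on $Q$ or $F'$.

\textbf{Step 4: the contact set is large.}
Time reversal preserves both regularity and our class of operators. So Theorem~\ref{th:suff} and Proposition~\ref{prop:corona} apply to $H^*$ in $\Omega_{\vp'}$. Let $\hat\nu'$ be the corresponding measure of Lemma~\ref{lem:bdry}. It is in $A_\infty$, with uniform constants.

Denote by $\hat\omega_\vp$ and $\hat\omega_{\vp'}$ the parabolic measures of $H^*$ in $\Omega_\vp\subset\Omega_{\vp'}$. Let $X=[z_Q-(0,100\ell^2),\ell]_\vp$. Its height above the graph of $\vp'$ is comparable to $\ell$. The two boundaries coincide over $F'$. Hence \eqref{eq:Fprime}, Lemma~\ref{lem:bdry}(c) and the maximum principle give
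\[
1\lesssim\frac{\hat\nu(F')}{\hat\nu(Q)}\approx\hat\omega_\vp^X(F')\le\hat\omega_{\vp'}^X(F')\lesssim\frac{\hat\nu'(F')}{\hat\nu'(Q)}\lesssim\Big(\frac{|F'|}{|Q|}\Big)^\kappa.
\]
Therefore $\vp$ agrees with the regular function $\vp'$ on a subset of $Q$ of measure at least $c|Q|$. By Lemma~\ref{lem:bp}, $\vp$ is regular.
\end{proof}

\section{Proofs of the main results}\label{sec:proof}

Theorem~\ref{th:suff} was proved in Section~\ref{sec:cme}.

\begin{proof}[Proof of Theorem~\ref{th:nec}]
Let $Q_0\in\D$. By Lemma~\ref{lem:tree} and Proposition~\ref{prop:lift}, $\psi$ agrees with a regular Lip(1,1/2) function, with uniform constants, on a set $F\subset Q_0$ with $|F|\ge|Q_0|/2$. By Lemma~\ref{lem:bp}, $\psi$ is regular.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:all}]
The implications (1) $\implies$ (2), (2) $\implies$ (3) and (3) $\implies$ (1) are Theorem~\ref{th:suff}, Proposition~\ref{prop:corona} and Theorem~\ref{th:nec}, respectively.
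\end{proof}

\begin{remark}[Order of the constants]
The Lipschitz constants of $\vp$ and $\vp'$ in Section~\ref{sec:lift} depend only on $n$ and on that of $\psi$, and so does $K_1$. The $A_\infty$ constants of $\nu$ then determine the bounds in \eqref{eq:U1} and \eqref{eq:Fprime}. These determine the regularity constant of $\vp'$, and in turn the $A_\infty$ constants of $\hat\nu'$. The lower bound for $|F'|$ comes last, and none of the earlier choices depends on it.
\end{remark}

\appendix
\section{The local form of regularity}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Let $Q$ have side $\ell$ and center $(x_Q,t_Q)$. The function $g=\vp-\vp(z_Q)-\vp^Q$ is Lip(1,1/2) and vanishes on $2Q$. Modulo a constant, for $(x,t)\in\frac32Q$,
\[
\Dh g(x,t)=c\int_{|s-t_Q|\ge4\ell^2}\Big(\frac{g(x,s)}{|s-t|^{3/2}}-\frac{g(x_Q,s)}{|s-t_Q|^{3/2}}\Big)ds.
\]
The integrand is $O(\ell|s-t_Q|^{-3/2}+\ell^2|s-t_Q|^{-2})$, so the integral is bounded. Thus $\Dh\vp-\Dh\vp^Q$ has bounded oscillation on $\frac32Q$. Every parabolic cube lies in $\frac32Q$ for some $Q\in\D$ of comparable size. So the condition in the lemma implies regularity.

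Conversely, let $\vp$ be regular, and let $Q'$ be concentric with $Q$, of side $4\ell$. The computation above applies to $Q'$. With the John--Nirenberg inequality, it gives a constant $c_Q$ such that
\[
\|\Dh\vp^{Q'}-c_Q\|_{L^2(6Q)}\lesssim|Q|^{1/2}.
\]
Since
\[
|\langle\Dh\vp^{Q'},\zeta_Q\rangle|\le\|\vp^{Q'}\|_\infty\|\Dh\zeta_Q\|_1\lesssim|Q|,
\]
we have $|c_Q|\lesssim1$. Finally, $\vp^Q=\zeta_Q\vp^{Q'}$, and $\|\vp^{Q'}\|_2\lesssim\ell|Q|^{1/2}$. The commutator $[\Dh,\zeta_Q]$ has kernel bounded by $C\min(\ell^{-2}|t-s|^{-1/2},|t-s|^{-3/2})$, so its norm on $L^2$ is $O(1/\ell)$. Hence $\|\Dh\vp^Q\|_2\lesssim|Q|^{1/2}$.
\end{proof}

\begin{thebibliography}{BHHLN23}

\bibitem[Ar68]{Ar} D. G. Aronson, \emph{Non-negative solutions of linear parabolic equations}, Ann. Sc. Norm. Super. Pisa Cl. Sci. \textbf{22} (1968), 607--694.

\bibitem[AEN18]{AEN18} P. Auscher, M. Egert and K. Nystr\"om, \emph{The Dirichlet problem for second order parabolic operators in divergence form}, J. \'Ec. polytech. Math. \textbf{5} (2018), 407--441.

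\bibitem[AEN20]{AEN20} P. Auscher, M. Egert and K. Nystr\"om, \emph{$L^2$ well-posedness of boundary value problems for parabolic systems with measurable coefficients}, J. Eur. Math. Soc. \textbf{22} (2020), 2943--3058.

\bibitem[BEFS26]{BEFS} S. Bortz, M. Egert, S. Ferris and O. Saari, \emph{The parabolic Dini-$\beta$ condition and absolute continuity of surface and caloric measure}, arXiv:2608.23240.

\bibitem[BFHH25]{BFHH} S. Bortz, S. Ferris, P. Hidalgo-Palencia and S. Hofmann, \emph{A variable coefficient free boundary problem for $L^p$-solvability of parabolic Dirichlet problems in graph domains}, arXiv:2503.00873.

\bibitem[BHHW26]{BHHW} S. Bortz, P. Hidalgo-Palencia, S. Hofmann and J. Warta, \emph{Parabolic uniform rectifiability is characterized by Carleson measure estimates for bounded caloric functions}, arXiv:2609.15374.

\bibitem[BHHLN23]{BHHLN} S. Bortz, J. Hoffman, S. Hofmann, J. L. Luna-Garc\'ia and K. Nystr\"om, \emph{Carleson measure estimates for caloric functions and parabolic uniformly rectifiable sets}, Anal. PDE \textbf{16} (2023), 1061--1088.

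\bibitem[BHMN25a]{BHMNa} S. Bortz, S. Hofmann, J. M. Martell and K. Nystr\"om, \emph{Solvability of the $L^p$ Dirichlet problem for the heat equation is equivalent to parabolic uniform rectifiability in the case of a parabolic Lipschitz graph}, Invent. Math. \textbf{239} (2025), 165--217.

\bibitem[BHMN25b]{BHMNb} S. Bortz, S. Hofmann, J. M. Martell and K. Nystr\"om, \emph{Solvability of the $L^p$ Dirichlet problem for the heat equation implies parabolic uniform rectifiability}, arXiv:2510.22047.

\bibitem[CFK81]{CFK} L. Caffarelli, E. Fabes and C. Kenig, \emph{Completely singular elliptic-harmonic measures}, Indiana Univ. Math. J. \textbf{30} (1981), 917--924.

\bibitem[CF74]{CF} R. Coifman and C. Fefferman, \emph{Weighted norm inequalities for maximal functions and singular integrals}, Studia Math. \textbf{51} (1974), 241--250.

\bibitem[DS93]{DS} G. David and S. Semmes, Analysis of and on uniformly rectifiable sets, Math. Surveys Monogr. 38, Amer. Math. Soc., 1993.

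\bibitem[DPP17]{DPP} M. Dindo\v s, S. Petermichl and J. Pipher, \emph{BMO solvability and the $A_\infty$ condition for second order parabolic operators}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{34} (2017), 1155--1180.

\bibitem[Do85]{Do} J. R. Dorronsoro, \emph{A characterization of potential spaces}, Proc. Amer. Math. Soc. \textbf{95} (1985), 21--31.

\bibitem[FGS86]{FGS} E. Fabes, N. Garofalo and S. Salsa, \emph{A backward Harnack inequality and Fatou theorem for nonnegative solutions of parabolic equations}, Illinois J. Math. \textbf{30} (1986), 536--565.

\bibitem[FSY99]{FSY} E. Fabes, M. Safonov and Y. Yuan, \emph{Behavior near the boundary of positive solutions of second order parabolic equations. II}, Trans. Amer. Math. Soc. \textbf{351} (1999), 4947--4961.

\bibitem[GMT18]{GMT} J. Garnett, M. Mourgoglou and X. Tolsa, \emph{Uniform rectifiability from Carleson measure estimates and $\varepsilon$-approximability of bounded harmonic functions}, Duke Math. J. \textbf{167} (2018), 1473--1524.

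\bibitem[Ha06]{Ha} M. Haase, The functional calculus for sectorial operators, Birkh\"auser, 2006.

\bibitem[Ho26]{Ho} J. Hoffman, \emph{Riesz transform bounds imply parabolic uniform rectifiability of graphs}, arXiv:2610.32534.

\bibitem[HKMP15]{HKMP} S. Hofmann, C. Kenig, S. Mayboroda and J. Pipher, \emph{Square function/non-tangential maximal function estimates and the Dirichlet problem for non-symmetric elliptic operators}, J. Amer. Math. Soc. \textbf{28} (2015), 483--529.

\bibitem[HL96]{HL96} S. Hofmann and J. L. Lewis, \emph{$L^2$ solvability and representation by caloric layer potentials in time-varying domains}, Ann. of Math. \textbf{144} (1996), 349--420.

\bibitem[HL01]{HL01} S. Hofmann and J. L. Lewis, \emph{The Dirichlet problem for parabolic operators with singular drift terms}, Mem. Amer. Math. Soc. \textbf{151} (2001).

\bibitem[HW25]{HW} S. Hofmann and J. Warta, \emph{A characterization of solvability of the parabolic $L^p$ Dirichlet problem on Lipschitz graph domains via Carleson measure estimates of bounded solutions}, arXiv:2509.04701.

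\bibitem[JK81]{JK} D. Jerison and C. Kenig, \emph{The Dirichlet problem in non-smooth domains}, Ann. of Math. \textbf{113} (1981), 367--382.

\bibitem[KW80]{KW} R. Kaufman and J.-M. Wu, \emph{Singularity of parabolic measures}, Compositio Math. \textbf{40} (1980), 243--250.

\bibitem[KKPT16]{KKiPT} C. Kenig, B. Kirchheim, J. Pipher and T. Toro, \emph{Square functions and the $A_\infty$ property of elliptic measures}, J. Geom. Anal. \textbf{26} (2016), 2383--2410.

\bibitem[KKPT00]{KKoPT} C. Kenig, H. Koch, J. Pipher and T. Toro, \emph{A new approach to absolute continuity of elliptic measure, with applications to non-symmetric equations}, Adv. Math. \textbf{153} (2000), 231--298.

\bibitem[LM95]{LM} J. L. Lewis and M. A. M. Murray, \emph{The method of layer potentials for the heat equation in time-varying domains}, Mem. Amer. Math. Soc. \textbf{114} (1995).

\bibitem[Ny97]{Ny97} K. Nystr\"om, \emph{The Dirichlet problem for second order parabolic operators}, Indiana Univ. Math. J. \textbf{46} (1997), 183--245.

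\bibitem[St80]{St} R. Strichartz, \emph{Bounded mean oscillation and Sobolev spaces}, Indiana Univ. Math. J. \textbf{29} (1980), 539--558.

\end{thebibliography}
\end{document}
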